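# Simple spectrum and Galois groups of random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d$ be a sufficiently large fixed integer. We prove that, with probability at least $1-n^{-cd}$, a uniformly random $d$-regular graph on $n$ vertices has $n$ distinct eigenvalues. Moreover, its nontrivial eigenvalues are the roots of a single irreducible polynomial, whose Galois group is alternating or symmetric. The main step is an asymptotic formula for the joint moments of the numbers of eigenvectors modulo a prime $p\le n^{cd}$. We combine it with the recent zero-free half-plane for Dedekind zeta functions.

## 1. Introduction

Let $G_{n,d}$ be a uniformly random simple $d$-regular graph on $[n]$, where $nd$ is even. Its adjacency matrix $A$ has the trivial eigenvalue $d$. Put
$$f_A(x)=\det(x-A)/(x-d)\in\mathbb Z[x].$$
For fixed $d$ and large $n$, are the eigenvalues of $A$ distinct with high probability? Is $f_A$ irreducible? These are the regular-graph versions of Babai's simple spectrum question and of the irreducibility conjecture of Babai and Vu–Wood (see [TV, Eb]).

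### Previous results

Tao and Vu [TV] proved that $G(n,1/2)$ has simple spectrum with high probability. This was extended to sparser Erdős–Rényi graphs, down to polylogarithmic average degree [LV, LL]. Irreducibility was proved under the extended Riemann hypothesis for matrices with independent entries [Eb], for dense symmetric matrices [FJSS], and for tridiagonal matrices [BGS]. All of these proofs rely on independent entries.

For $G_{n,d}$ with fixed $d\ge3$, the best results we know of are as follows.

* The matrix $A$ is nonsingular with high probability [Hu, Me, NW]. Huang's bound on the failure probability is a small negative power of $n$. For digraphs, Nguyen and Pan [NP] obtain $n^{-1/3+o(1)}$. These proofs work modulo primes smaller than $n$.
* Optimal rigidity [HMY] bounds all multiplicities by $n^{o(1)}$.
* Bulk universality was proved recently [O1, HHW]. The gap statement in [HHW] implies that all but $o(n)$ eigenvalues are simple.

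To our knowledge, neither simple spectrum nor irreducibility was known for any fixed $d\geq3$.

### New results

**Theorem 1.** *There are absolute constants $c>0$, $d_0$ and $n_0$ such that the following holds for $n\ge n_0$ and $d_0\le d\le c\log n$. With probability at least $1-n^{-cd}$, the polynomial $f_A$ of $G_{n,d}$ is irreducible over $\mathbb Q$, and its Galois group is $\mathrm{Alt}(n-1)$ or $\mathrm{Sym}(n-1)$. In particular, all eigenvalues of $A$ are then simple.*

For fixed $d$, two given vertices have the same neighbours with probability of order $n^{-d}$, and then $f_A(0)=0$. So the probability bound is optimal up to the value of $c$.

**Corollary 2.** *With the same probability, $A$ is nonsingular, and every nontrivial eigenvector $v$ has the following property: the only rational linear relations among its entries are the multiples of $\sum_i v_i=0$. In particular, its entries are nonzero and pairwise distinct.*

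The main estimate concerns the configuration model. Let $H=[n]\times[d]$ be the set of half-edges, let $N=nd$, and let $\mathcal P$ be a uniformly random perfect matching of $H$. Let $A$ be the adjacency matrix of the resulting multigraph, with each loop contributing $2$ to the diagonal. For $\lambda\in\mathbb F_p$ write
$$r(\lambda)=\dim_{\mathbb F_p}\ker(A-\lambda).$$

**Theorem 3.** *For every $k\ge1$ there are $c_k>0$ and $C_k$ such that the following holds in the configuration model. Let $n\ge C_k$ and $C_k\le d\le\log n$, and let $p$ be a prime with $100<p\le n^{c_kd}$.*

*(a) For distinct $\lambda_1,\dots,\lambda_k\in\mathbb F_p\setminus\{d\}$,*
$$\mathbb E\prod_{j=1}^k\big(p^{r(\lambda_j)}-1\big)=1+O_k(n^{-d/50}).$$

*(b) $\mathbb E\,p^{r(d)}=2p+O(n^{-d/50})$.*

We have not optimised $d_0$. The degrees $3\le d<d_0$ remain open, and we do not exclude the alternating group.

### External inputs

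Theorem 3 is proved using only standard inequalities. To deduce Theorem 1 we use classical facts about number fields and the following three results.

**(I)** For every number field $K$, the function $\zeta_K(s)$ has no zero with $\operatorname{Re}s>\theta:=31/32$ (Cureton–Thorner [CT, Theorem 1.1], building on [O2]; see also [Li]).

**(II)** For $d\le\log n$, the configuration model is simple with probability $\exp(-(d^2-1)/4+o(1))$ [Mc]. Conditioned on being simple, it is distributed as $G_{n,d}$.

**(III)** A $4$-transitive permutation group of degree at least $25$ contains the alternating group. This follows from the classification of finite simple groups [Ca].

Input (I) comes from a recent preprint with an accompanying Lean formalisation, and we use it as a black box. Any absolute constant $\theta<1$ would suffice. Input (III) is not needed for irreducibility or simple spectrum. The singularity bound $n^{-cd}$ needs only Theorem 3 and (II).

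### Method

We follow the plan that Bary-Soroker, Garzoni and Sodin [BGS] used for tridiagonal matrices, building on Breuillard and Varjú [BV]. One shows that the events "$\lambda_j$ is an eigenvalue modulo $p$" behave independently for distinct $\lambda_1,\dots,\lambda_k$. The prime ideal theorem turns this into $k$-transitivity of the Galois group. In [BGS], independence comes from a random walk of transfer matrices on $\mathrm{PSL}_2(\mathbb F_p)^k$. The walk mixes unless there is an algebraic obstruction, and distinctness of the $\lambda_j$ rules one out.

An expander has no transfer matrices of bounded size. In the Weil representation, however, a transfer matrix is a Fourier transform followed by a quadratic phase. This description makes sense on any graph: put a Fourier kernel on each edge and a phase at each vertex, as in (2) below. The algebraic obstructions become Lagrangian subspaces, and distinctness of the $\lambda_j$ forces the relevant ones to split as products.

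The mixing estimate, Proposition 4, needs a new proof. It borrows the boosting proof of the dense model theorem [TTV], a counting idea of Alon and Rödl [AR], the tensor description of permanents [MN], and Halász's sumset argument [Ha]. Related Fourier expansions for symmetric matrices appear in [Wo].

## 2. The Fourier expansion and its main term

Fix $k$, and set
$$\ell=40000,\qquad \kappa=\frac1{100\ell},\qquad \gamma=\frac{\kappa^4}{1600}.$$
Let $\sigma\le1/20$ be a sufficiently small positive absolute constant, and put
$$\delta=\min\Big(\frac{\gamma\sigma}{24},\frac1{2k+5}\Big),\qquad c_k=\frac{\delta}{64k},\qquad h=\delta d,\qquad q=p^k.$$
In Sections 2–4, $d$ and $n$ are large in terms of $k$; in particular $h>4$. The hypotheses of Theorem 3 give
$$q\le n^{h/64},\qquad \log q\le\log^2n. \tag{1}$$

Let $W=\mathbb F_p^k\times\mathbb F_p^k$, so that $|W|=q^2$. Equip $W$ with the nondegenerate symmetric form
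$$B\big((v,\xi),(v',\xi')\big)=v\cdot\xi'+v'\cdot\xi .$$
Write $e_p(t)=e^{2\pi it/p}$, $\chi(x,y)=e_p(B(x,y))$ and $\hat f(u)=\sum_xf(x)\chi(x,u)$. All norms of functions on $W$ use counting measure.

A subspace $L$ is *Lagrangian* if $L=L^\perp$. A *flat* is a coset of a Lagrangian subspace. Each flat has $q$ points, and there are at most $q^{2k+2}$ flats. We call $z\in W^n$ *flat* if all its coordinates lie in one flat.

For $z\in W^n$ and a half-edge $a$ at the vertex $i$, write $z_a=z_i$. Define
$$\varphi(z)=\mathbb E\prod_{\{a,b\}\in\mathcal P}\chi(z_a,z_b).$$
By orthogonality of characters,
$$p^{r(\lambda)}=p^{-n}\sum_{v,\xi\in\mathbb F_p^n}e_p\big(\xi^T(A-\lambda)v\big).$$
Multiply these identities for $\lambda_1,\dots,\lambda_k$ and group the variables by vertex. With $Q(v,\xi)=\sum_j\lambda_jv_j\xi_j$ on $W$, we obtain
$$\mathbb E\prod_{j=1}^kp^{r(\lambda_j)}=q^{-n}\sum_{z\in W^n}\varphi(z)\prod_{i=1}^ne_p(-Q(z_i)). \tag{2}$$

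**Proposition 4.** $\displaystyle q^{-n}\sum_{z\text{ not flat}}|\varphi(z)|\le n^{-d/50}$.

*Proof of Theorem 3, given Proposition 4.* It remains to evaluate the contribution of flat $z$ to (2). Two distinct flats share at most $q/p$ points. Hence we may sum over $\Lambda^n$ separately for each flat $\Lambda$, with total error at most $q^{4k+4}p^{-n}$.

If $z\in\Lambda^n$, then $B(z_a-z_b,z_a-z_b)=0$ for all $a,b$. So for every matching $\mathcal P$,
$$\sum_{\{a,b\}\in\mathcal P}B(z_a,z_b)=\frac d2\sum_iB(z_i,z_i).$$
Write $W=W_1\oplus\dots\oplus W_k$, where $W_j$ is the plane with coordinates $(v_j,\xi_j)$. Let $\Delta$ be the self-adjoint map acting on $W_j$ as the scalar $d-\lambda_j$, and put $P(x)=\frac12B(x,\Delta x)$. The contribution of $\Lambda^n$ to (2) is
$$\Big(\frac1q\sum_{x\in\Lambda}e_p(P(x))\Big)^n .$$
By the Gauss sum bound, this has modulus at most $p^{-n/2}$ unless $P$ is constant on $\Lambda$. By (1), all these errors are negligible.

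In case (b), take $k=1$. Then $P=0$, and each of the $2p$ flats contributes $1$.

In case (a), suppose that $P$ is constant on $\Lambda=u+L$. Then $B(y,\Delta y)=B(u,\Delta y)=0$ for all $y\in L$. Polarisation gives $\Delta L\subseteq L^\perp=L$. Since $\Delta$ is invertible, $\Delta L=L$, and therefore $u\in L^\perp=L$.

The scalars $d-\lambda_j$ are distinct, so $L=\bigoplus_j(L\cap W_j)$. Each summand is isotropic and $\dim L=k$, so each summand is one of the two coordinate axes of $W_j$. Conversely, $P$ vanishes on each of these $2^k$ Lagrangian subspaces. Thus
$$\mathbb E\prod_jp^{r(\lambda_j)}=2^k+O(n^{-d/50}).$$
Apply this to every subfamily of the $\lambda_j$ and expand the product in (a). The main term is $(2-1)^k=1$. ∎

## 3. Estimates for $\varphi$

### 3.1 A switching bound

Let $\nu$ be the empirical probability measure of $z_1,\dots,z_n$, and put
$$\rho(u)=\big(1-|\hat\nu(u)|^2\big)^{1/2}.$$
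If $X,X'$ are independent with law $\nu$, then $\rho(u)^2=\frac12\mathbb E|1-\chi(u,X-X')|^2$. Hence $\rho$ is even and $\rho(u+u')\le\rho(u)+\rho(u')$.

Call two vertices $i,j$ *far* if $\rho(z_i-z_j)>\kappa$. For each $z$, fix a maximal collection of disjoint far pairs, and let $D=D(z)$ be the set of vertices it covers. By maximality,
$$\rho(z_i-z_j)\le\kappa\qquad\text{for all }i,j\notin D. \tag{3}$$

**Lemma 5.** $|\varphi(z)|\le\exp(-\gamma d|D|)$.

*Proof.* Assume $D\neq\emptyset$. The far pairs yield $d|D|/2$ disjoint couples $\{a,a'\}$ of half-edges with $\rho(z_a-z_{a'})>\kappa$. Let
$$t=\lfloor\kappa^2d|D|/100\rfloor\ge\kappa^2d|D|/200.$$

Perform $t$ steps. In each step, take the first couple $\{a,a'\}$ whose members are both unused. Reveal whether $\{a,a'\}\in\mathcal P$ and, if not, reveal the *unordered* set $\{b,b'\}$ of their partners. Declare these two or four half-edges used. A couple is always available because $4t<d|D|/2$.

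Given everything revealed, each quadruple is matched in one of two ways. These choices are uniform, mutually independent, and independent of the rest of $\mathcal P$. Thus $|\varphi(z)|\le\mathbb E\prod_{j\le t}g_j$, where $g_j=1$ if the $j$th couple belongs to $\mathcal P$, and otherwise
$$g_j=\tfrac12\big|1+\chi(z_a-z_{a'},z_b-z_{b'})\big|.$$

If $(b,b')$ were uniform in $H^2$, the square of this expression would have mean $1-\rho(z_a-z_{a'})^2/2$. So $1-g_j$ would have mean at least $\kappa^2/4$.

In reality, given the past, each ordered pair of distinct unused half-edges other than $a,a'$ is the pair of partners with probability at least $N^{-2}$. The remaining pairs form a fraction at most $(8t+5)/N\le\kappa^2/8$ of $H^2$. Hence $\mathbb E[g_j\mid\text{past}]\le1-\kappa^2/8$, and $|\varphi(z)|\le e^{-\kappa^2t/8}$. ∎

### 3.2 A small family of majorants

Lemma 5 saves at most a constant factor per vertex, whereas the sum in Proposition 4 has $q^{2n}$ terms. The next two lemmas recover the missing factor of $q$ per vertex.

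For $f:W\to[0,\infty)$, define
$$T(f)=\sum_{x,x'}f(x)f(x')|\hat f(x-x')|^2=\sum_{x,x',y,y'}f(x)f(x')f(y)f(y')\,\chi(x-x',y-y').$$
In the last expression, replace the four copies of $f$ by $g$ one at a time, summing first over the variable being changed. This gives
$$|T(f)-T(g)|\le4R^3\|\hat f-\hat g\|_\infty\qquad\text{if }\|f\|_1,\|g\|_1\le R. \tag{4}$$

**Lemma 6.** *There is a family $\mathcal M$ of at most $\exp(n^{1/3})$ functions $m:W\to(0,\infty)$, each with $\sum_xm(x)=2q$, having the following property. For every probability measure $\tau$ on $W$, some $m\in\mathcal M$ satisfies $T(m^{-2/h}\tau)\le2$.*

*Proof.* For a probability measure $\mu$ on $W$, put
$$m_\mu=q\mu+q^{-1},\qquad \omega_\mu=m_\mu^{-2/h}.$$
Then $\sum m_\mu=2q$, and $\omega_\mu\le q^{2/h}\le R:=n^{1/32}$ by (1).

We first show that $T(\omega_\mu\mu)\le1$. The function $f=\omega_\mu\mu$ satisfies $f\le q^{-2/h}\mu^{1-2/h}$, so $\|f\|_{h/(h-2)}\le q^{-2/h}$. Let $\tilde f(x)=f(-x)$. The Hausdorff–Young inequality and Young's convolution inequality give
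$$\|\hat f\|_{h/2}\le|W|^{2/h}q^{-2/h}=q^{2/h},\qquad \|f*\tilde f\|_{h/(h-4)}\le q^{-4/h}.$$
By Hölder's inequality, $T(f)=\sum_u(f*\tilde f)(u)|\hat f(u)|^2\le1$.

Now fix $\tau$. Start with $\mu$ uniform, and update $\mu$ as follows for as long as $T(\omega_\mu\tau)>2$. By (4), some Fourier coefficient of $\omega_\mu(\tau-\mu)$ has modulus at least $1/(4R^3)$. So there are $u\in W$ and $\iota\in\{\pm1,\pm i\}$ such that
$$g(x)=R^{-1}\omega_\mu(x)\operatorname{Re}\big(\iota\chi(x,u)\big)$$
satisfies $|g|\le1$ and $\tau(g)-\mu(g)\ge\eta:=1/(8R^4)$. Replace $\mu$ by $\mu'=\mu e^{\eta g}/\mu(e^{\eta g})$.

Hoeffding's lemma gives $\log\mu(e^{\eta g})\le\eta\mu(g)+\eta^2/2$. Hence the relative entropy satisfies
$$\mathrm{KL}(\tau\|\mu')=\mathrm{KL}(\tau\|\mu)-\eta\tau(g)+\log\mu(e^{\eta g})\le\mathrm{KL}(\tau\|\mu)-\eta^2/2 .$$
It is nonnegative and initially at most $2\log q$. So the process stops after at most $256n^{1/4}\log q$ updates.

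The final $\mu$ is determined by the sequence of pairs $(u,\iota)$. By (1), the number of such sequences is at most
$$(4q^2+1)^{256n^{1/4}\log q}\le\exp(n^{1/3}).$$
Let $\mathcal M$ consist of the corresponding functions $m_\mu$. ∎

**Lemma 7.** *Let $z\in W^n$, and let $S\subseteq[n]$ have size $s$, where $s\le n/2$ or $s=n$. Then there are $m\in\mathcal M$ and $S\subseteq F\subseteq[n]$ with $|F|\le2s$ such that*
$$|\varphi(z)|^\delta\le e^{3\delta ds}\prod_{i\in F}m(z_i).$$

*Proof.* The case $s=0$ is trivial. Let $H_1$ be the set of half-edges at $S$, let $H_2=H\setminus H_1$, and put $N_j=|H_j|$. Thus $N_1=ds$. When $s=n$, all factors below that refer to $H_2$ are omitted.

Let $\tau$ be the average of the empirical measures of $(z_i)_{i\in S}$ and $(z_i)_{i\notin S}$, with $\tau=\nu$ if $s=n$. Take $m$ from Lemma 6. For $a\in H_j$ put $w_a=m(z_a)^{-2/h}/N_j$. Define two $H\times H$ matrices by
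$$\mathsf X_{ab}=\chi(z_a,z_b),\qquad M_{ab}=\sqrt{w_aw_b}\;\mathsf X_{ab}.$$
We have $\operatorname{tr}\big((MM^*)^2\big)=T(2m^{-2/h}\tau)\le32$, where the factor $2$ is absent if $s=n$. So the operator norm satisfies $\|M\|\le3$.

For a set $U\subseteq H$ of size $t$, let $e_U$ be the normalised symmetrisation of $\bigotimes_{a\in U}e_a$. These tensors are orthonormal. For $|I|=t$, the permanent of the submatrix $M[I,U]$ is the $(e_I,e_U)$ matrix coefficient of $M^{\otimes t}$. Bessel's inequality therefore gives
$$\sum_{|U|=t}\big|\operatorname{per}M[I,U]\big|^2\le3^{2t}. \tag{5}$$

For each pair of $\mathcal P$ that meets $H_1$, choose a *tail*: its element in $H_1$, decided by a fair coin if both elements lie there. Let $I$ be the set of tails, let $t=|I|$, and let $J=H_1\setminus I$. Let $O\subseteq H_2$ be the set of half-edges matched into $H_1$. Its size is $t'=2t-N_1\le N_1$.

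Given $I$, the set $O$ is a uniform $t'$-subset of $H_2$. Given $I$ and $O$, the matching induces a uniform bijection $I\to J\cup O$, independent of the remaining pairs. Therefore
$$|\varphi(z)|\le\mathbb E\,\frac{|\operatorname{per}\mathsf X[I,J\cup O]|}{t!}
=\mathbb E\,\frac{|\operatorname{per}M[I,J\cup O]|}{t!}\,N_1^{N_1/2}N_2^{t'/2}\prod_{a\in H_1\cup O}m(z_a)^{1/h}.$$

If $s=n$, let $F=S$. Otherwise consider $s$ vertices outside $S$ with the largest values of $m(z_i)$, and form $F$ by adding to $S$ those among them with $m(z_i)>1$. Since $|O|\le ds$, the last product is always at most $\prod_{i\in F}m(z_i)^{d/h}$.

By (5) and Cauchy–Schwarz,
$$\mathbb E\Big[\,|\operatorname{per}M[I,J\cup O]|\ \Big|\ I\Big]\le3^t\binom{N_2}{t'}^{-1/2}\le3^t(N_1/N_2)^{t'/2}.$$
Since $(N_1+t')/2=t$ and $(3N_1)^t/t!\le e^{3N_1}$, we conclude that
$$|\varphi(z)|\le e^{3ds}\prod_{i\in F}m(z_i)^{d/h}.$$
Raise this to the power $\delta=h/d$. ∎

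### 3.3 The structure of $z$ when $D$ is small

**Lemma 8.** *There is a family $\mathcal C$ of at most $\exp(n^{1/3})$ pairs $(X,Y)$ of subsets of $W$, each satisfying*
$$|X||Y|\le4q^2,\qquad |X|\le q/100,$$
*such that every $z$ with $|D(z)|\le n/20$ has one of the following properties.*

1. *All $z_i$ with $i\notin D$ lie in one flat.*
2. *For some $(X,Y)\in\mathcal C$, we have $z_i\in Y$ for all $i\notin D$, and $z_i\in X$ for at least $0.9n$ indices $i$.*

*Proof.* Sample from $\nu$ and apply Hoeffding's inequality with a union bound over $W$. This yields an empirical measure $\nu'$ of $O(\log q)$ points with $\|\hat\nu'-\hat\nu\|_\infty\le\kappa^2/2$. Define $\rho'$ from $\nu'$ as $\rho$ was defined from $\nu$. Then $|\rho'^2-\rho^2|\le\kappa^2$.

Let $V=\{u:\rho'(u)\le2\kappa\}$. This set is symmetric and contains $0$. By (3), it contains $z_i-z_j$ for all $i,j\notin D$. Let $U$ be the $3\ell$-fold sumset of $V$. For $u\in U$, subadditivity gives $\rho'(u)\le6\ell\kappa=0.06$, so $\rho(u)^2\le0.01$.

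Put
$$\psi(x)=\frac1{|U|}\sum_{u\in U}\chi(x,u)\in[-1,1],\qquad X_0=\{x:\psi(x)\ge1/2\}.$$
Parseval's identity gives $|X_0|\le4q^2/|U|$. Also,
$$\frac1{n^2}\sum_{i,j}\big(1-\psi(z_i-z_j)\big)=\frac1{|U|}\sum_{u\in U}\rho(u)^2\le0.01 .$$
So for some $j\notin D$, the average over $i$ is at most $0.02$. For this $j$, at most $0.04n$ indices $i$ have $z_i-z_j\notin X_0$. Hence at least $0.9n$ indices have $z_i-z_j\in X_0\cap V$.

Suppose first that $U$ is not a subgroup. It is the ball of radius $3\ell$ in the Cayley graph generated by $V$, so this graph contains a geodesic of length $3\ell$ starting at $0$. The unit balls around its points at distances $0,3,\dots,3\ell-3$ are disjoint translates of $V$ inside $U$. Thus $|U|\ge\ell|V|$. Take $X=z_j+(X_0\cap V)$ and $Y=z_j+V$. Then
$$|X|^2\le|X||Y|\le4q^2/\ell=(q/100)^2,$$
and property 2 holds.

Suppose next that $U$ is a subgroup, so that $X_0=U^\perp$. If $U=U^\perp$, property 1 holds. Otherwise $\dim(U\cap U^\perp)\le k-1$. Take $X=z_j+(U\cap U^\perp)$ and $Y=z_j+U$. Then $|X||Y|\le q^2$ and $|X|\le q/p\le q/100$, and property 2 holds.

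In both cases $(X,Y)$ is determined by $\nu'$ and $z_j$. By (1), there are at most $q^{O(\log q)}\le\exp(n^{1/3})$ possibilities. ∎

### 3.4 Vectors close to a flat

Let $\Lambda=u+L$ be a flat, and suppose that $S=\{i:z_i\notin\Lambda\}$ has size $s=\varepsilon n$, where $0<\varepsilon\le\sigma$. Call $z$ *biased* (with respect to $\Lambda$) if
$$\Big|\sum_{i\notin S}\chi(x,z_i)\Big|>\varepsilon^{1/4}(n-s)\qquad\text{for some }x\notin L.$$

**Lemma 9.** *If $z$ is not biased, then $|\varphi(z)|\le\varepsilon^{ds/10}$.*

*Proof.* Translating every $z_i$ by $-u$ changes $\sum_{\{a,b\}\in\mathcal P}B(z_a,z_b)$ by a quantity independent of $\mathcal P$. It therefore preserves $|\varphi(z)|$, and it also preserves bias. So assume $\Lambda=L$. Define $H_1,H_2,N_1,N_2$ as in Lemma 7. Pairs inside $H_2$ now contribute the factor $1$.

Expose the partners of the half-edges of $H_1$ one at a time. Each exposure produces a pair inside $H_1$ with conditional probability at most $2\varepsilon$. So the probability that there are at least $N_1/4$ such pairs is at most $2^{N_1}(2\varepsilon)^{N_1/4}$.

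Condition on the pairs inside $H_1$, and suppose there are fewer than $N_1/4$. The remaining half-edges $a_1,\dots,a_t$ of $H_1$, where $t\ge N_1/2$, are matched by a uniform injection $\pi$ into $H_2$. The function $f_j(b)=\chi(z_{a_j},z_b)$ has mean of modulus at most $\varepsilon^{1/4}$ on $H_2$.

Generate $\pi$ as follows. Successively choose disjoint uniformly random blocks $G_1,\dots,G_t\subseteq H_2$ of size $\lceil\varepsilon^{-1/2}\rceil$. Then choose $\pi(a_j)$ uniformly in $G_j$, independently for each $j$. This gives
$$\Big|\mathbb E\prod_jf_j(\pi(a_j))\Big|\le\mathbb E\prod_j\Big|\frac1{|G_j|}\sum_{b\in G_j}f_j(b)\Big|.$$

The blocks cover at most $4\sqrt\varepsilon N_2$ half-edges. So, given the earlier blocks, the mean of $f_j$ over the available half-edges has modulus at most
$$\frac{\varepsilon^{1/4}+4\sqrt\varepsilon}{1-4\sqrt\varepsilon}\le2\varepsilon^{1/4}.$$
The average of $f_j$ over $G_j$ has conditional variance at most $1/|G_j|\le\sqrt\varepsilon$. Its modulus therefore has conditional expectation at most $3\varepsilon^{1/4}$. Altogether, since $\sigma$ is small,
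$$|\varphi(z)|\le2^{N_1}(2\varepsilon)^{N_1/4}+(3\varepsilon^{1/4})^{N_1/2}\le\varepsilon^{N_1/10}.\qquad∎$$

Biased vectors are rare, in the following sense. Let $F\supseteq S$ with $|F|\le2s$. If $z$ is biased, then
$$\Big|\sum_{i\notin F}\chi(x,z_i)\Big|\ge\varepsilon^{1/4}n/2\qquad\text{for some }x\notin L.$$
For $x\notin L$, the function $\chi(x,\cdot)$ has mean zero on $\Lambda$. Apply Hoeffding's inequality to its real and imaginary parts, and sum over $x$. The proportion of tuples $(z_i)_{i\notin F}\in\Lambda^{[n]\setminus F}$ that satisfy the displayed condition is then at most
$$4q^2\exp(-\sqrt\varepsilon\,n/16). \tag{6}$$

## 4. Proof of Proposition 4

Write $|\varphi|^{1/2}=|\varphi|^\delta|\varphi|^{1/2-\delta}$. For any $S$ as in Lemma 7, Lemmas 5 and 7 provide $m$ and $F$ such that
$$|\varphi(z)|\le|\varphi(z)|^{1/2}\le\exp\big(3\delta ds-\gamma d|D|/4\big)\prod_{i\in F}m(z_i). \tag{7}$$
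If $S\subseteq D$, the exponential factor is at most $1$. By Lemma 8, the following three classes cover all non-flat $z$.

**Class 1: $|D|>\sigma n$.** Use (7) with $S=[n]$, and sum over $m\in\mathcal M$. For large $d$, the sum of $|\varphi(z)|$ over this class is at most
$$e^{-\gamma\sigma dn/8}\,|\mathcal M|\,(2q)^n\le e^{-n}q^n.$$

**Class 2: $|D|\le\sigma n$ and property 2 of Lemma 8 holds.** Use (7) with $S=D$, so that $|F|\le0.1n$. Let $I_X$ be the set of $i\notin F$ with $z_i\in X$, and let $I_Y$ be the set of the other $i\notin F$. Then $|I_X|\ge0.8n$, $|I_Y|\le0.1n$, and $z_i\in Y$ for $i\in I_Y$.

Fix $m$, the pair $(X,Y)$, and the partition $(F,I_X,I_Y)$. The sum of $\prod_{i\in F}m(z_i)$ over the corresponding $z$ is at most
$$(2q)^{|F|}\,(|X||Y|)^{|I_Y|}\,|X|^{|I_X|-|I_Y|}\le(2q)^n\,100^{-0.7n}.$$
There are at most $3^n\exp(2n^{1/3})$ choices of these data. Since $6\cdot100^{-0.7}<1/4$, this class contributes at most $e^{-n}q^n$.

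**Class 3: $|D|\le\sigma n$, property 1 holds, and $z$ is not flat.** There is a flat $\Lambda$ for which $S=\{i:z_i\notin\Lambda\}$ is a nonempty subset of $D$. Let $\Sigma_s$ be $q^{-n}$ times the sum of $|\varphi(z)|$ over such $z$ with $|S|=s=\varepsilon n$.

Suppose $s<\sqrt n$. There are at most $q^{2k+2}(nq^2)^s$ choices of $\Lambda$, $S$ and $(z_i)_{i\in S}$, and $q^{n-s}$ choices of the other coordinates. Use Lemma 9 for unbiased $z$, and use (6) with $F=S$ for biased $z$. Since $\varepsilon\le n^{-1/2}$ and $\sqrt\varepsilon\,n\ge sn^{1/4}$,
$$\Sigma_s\le\big(4nq^{2k+5}\big)^s\Big(n^{-ds/20}+e^{-sn^{1/4}/16}\Big)\le2n^{-ds/40}.$$
The last step uses $q^{2k+5}\le n^{d/64}$ and $C_k\le d\le\log n$.

Suppose $\sqrt n\le s\le\sigma n$. Use (7) with this $S$, and fix $\Lambda,S,F,m$. The sum of $\prod_{i\in F}m(z_i)$ over all $z$ with $z_i\in\Lambda$ for $i\notin F$ equals
$$(2q)^{|F|}q^{n-|F|}\le4^sq^n.$$
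For unbiased $z$, the unused factor $|\varphi(z)|^{1/2}$ is at most $\varepsilon^{ds/20}$. For biased $z$, the coordinates outside $F$ are restricted to a set of density at most (6).

There are at most $(e/\varepsilon)^{2s}$ choices of $(S,F)$. Moreover, $4q^2\cdot q^{2k+2}\cdot|\mathcal M|\le e^s$ by (1). Since $\sigma$ is small and $d$ is large,
$$\Sigma_s\le\big(4e^3\varepsilon^{-2}\big)^s\Big(\varepsilon^{ds/20}+e^{-s/(16\sqrt\varepsilon)}\Big)\le2e^{-s}.$$

Adding the three classes gives
$$q^{-n}\sum_{z\text{ not flat}}|\varphi(z)|\le2e^{-n}+2\sum_{s\ge1}n^{-ds/40}+2ne^{-\sqrt n}\le n^{-d/50}.$$
This proves Proposition 4, and with it Theorem 3. ∎

## 5. From primes to the Galois group

Fix a smooth function $w\ge0$ supported in $[1,2]$ with $\int w=1$. The next lemma is a standard consequence of (I). See [FSW] for a full Chebotarev theorem of this kind.

**Lemma 10.** *Let $K$ be a number field of degree $n_K$ and discriminant $D_K$. For $x\ge2$,*
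$$\sum_{\mathfrak p:\ \mathrm N\mathfrak p\text{ prime}}w(\mathrm N\mathfrak p/x)\log\mathrm N\mathfrak p=x+O\big(x^\theta(\log|D_K|+n_K)\big),$$
*with an implied constant independent of $K$.*

*Proof.* The Mellin transform $\tilde w$ is entire and decays rapidly in vertical strips. Move the integral of $-(\zeta_K'/\zeta_K)(s)\tilde w(s)x^s$ from $\operatorname{Re}s=2$ to $\operatorname{Re}s=-1/2$.

Both the number of nontrivial zeros with ordinate in $[t,t+1]$ and the value $|(\zeta_K'/\zeta_K)(-1/2+it)|$ are $O(\log|D_K|+n_K\log(|t|+2))$; see [LO, §§5–6]. The order of vanishing at $0$ is less than $n_K$. Hence
$$\sum_{\mathfrak p}\sum_{j\ge1}w(\mathrm N\mathfrak p^j/x)\log\mathrm N\mathfrak p=x-\sum_{\varrho}\tilde w(\varrho)x^\varrho+O(\log|D_K|+n_K),$$
where $\varrho$ runs over the nontrivial zeros. By (I), the sum over zeros is $O(x^\theta(\log|D_K|+n_K))$. The terms in which $\mathrm N\mathfrak p^j$ is not prime contribute $O(n_K\sqrt x)$. ∎

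Let $A$ be an outcome of the configuration model with $f_A(d)\ne0$. Let $Z$ be the set of distinct roots of $f_A$, and let $\Gamma$ be its Galois group. Give each $\Gamma$-orbit of $k$-tuples $(\alpha_1,\dots,\alpha_k)$ of distinct elements of $Z$ the weight $\prod_j\operatorname{mult}(\alpha_j)$. Let $\mathcal O_k$ be the total weight of these orbits. In particular, $\mathcal O_1$ counts the irreducible factors of $f_A$ with multiplicity.

For a prime $p$, put
$$R_k(p)=\sum_{\substack{\lambda_1,\dots,\lambda_k\in\mathbb F_p\setminus\{d\}\\ \text{distinct}}}\ \prod_{j=1}^kr(\lambda_j).$$

**Lemma 11.** *If $f_A(d)\ne0$, $d\le\log n$, $k\le4$ and $x\ge2$, then*
$$\mathcal O_k\le\frac1x\sum_pw(p/x)\,R_k(p)\log p+O(n^7x^{\theta-1}).$$

*Proof.* Choose a representative $\alpha=(\alpha_1,\dots,\alpha_k)$ of each orbit, and let $K=\mathbb Q(\alpha)$. Then $n_K$ is the size of the orbit, so the weighted sum of $n_K$ over all orbits is at most $n^k$.

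All roots lie in $[-d,d]$. So each field $\mathbb Q(\alpha_j)$ has root discriminant at most $(2d)^n$. The root discriminant of a compositum is at most the product of the root discriminants. Therefore $\log|D_K|\le n_Kkn\log(2d)$.

Let $\mathcal D$ be the discriminant of the monic polynomial with simple roots $Z\cup\{d\}$. It is a nonzero integer with $\log|\mathcal D|\le n^2\log(2d)$. Let $p\nmid\mathcal D$. A prime $\mathfrak p$ of $K$ of norm $p$ gives a tuple $\lambda=\alpha\bmod\mathfrak p$ of distinct elements of $\mathbb F_p\setminus\{d\}$.

We claim that $\lambda$ determines both the orbit and $\mathfrak p$. Fix a prime $\mathfrak P$ of the splitting field above $p$. We have $\mathfrak p=K\cap g^{-1}\mathfrak P$ for some $g\in\Gamma$, and then $\lambda=g\alpha\bmod\mathfrak P$. Reduction modulo $\mathfrak P$ is injective on $Z$. So $\lambda$ determines $g\alpha$, which determines the orbit, the restriction $g|_K$, and $\mathfrak p$.

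Since $A$ is real symmetric, $A-\alpha_j$ has rank $n-\operatorname{mult}(\alpha_j)$. Rank cannot increase under reduction, so $r(\lambda_j)\ge\operatorname{mult}(\alpha_j)$. Consequently, for $p\nmid\mathcal D$,
$$R_k(p)\ge\sum_{\text{orbits}}(\text{weight})\cdot\#\{\mathfrak p\text{ of }K:\mathrm N\mathfrak p=p\}.$$
Multiply by $w(p/x)\log p$, sum over $p$, and apply Lemma 10 to each $K$. Omitting the primes that divide $\mathcal D$ costs $O(n_Kn^2\log(2d))$ for each field. The total weighted error is $O(n^{k+2}x^\theta\log(2d))$, which is $O(n^7x^\theta)$. ∎

*Proof of Theorem 1.* We first work in the configuration model. Let $x=\frac12n^{c_4d}$. Theorem 3 applies to every prime $p\in[x,2x]$ and every $k\le4$.

Let $\mathcal E$ be the event $f_A(d)\ne0$. If $\mathcal E$ fails, then $r(d)\ge2$ modulo every prime. Theorem 3(b) and Markov's inequality give $\mathbb P(\mathcal E^c)\le3/x$.

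We have $(p-1)r\le p^r-1$ for every integer $r\ge0$, and the sum defining $R_k(p)$ has at most $(p-1)^k$ terms. So Theorem 3(a) gives
$$\mathbb E\,R_k(p)\le1+O(n^{-d/50}).$$
Take expectations in Lemma 11, and use Lemma 10 with $K=\mathbb Q$. For $k\le4$ we obtain
$$\mathbb E[\mathcal O_k\mathbf 1_{\mathcal E}]\le1+O\big(n^{-d/50}+n^7x^{\theta-1}\big)\le1+O(n^{-c'd}), \tag{8}$$
where $c'=c_4(1-\theta)/2$ and $d_0$ is taken large enough.

On $\mathcal E$, the quantity $\mathcal O_1$ is a positive integer. Hence
$$\mathbb P(\mathcal E,\ \mathcal O_1\ge2)\le\mathbb E[\mathcal O_1\mathbf 1_{\mathcal E}]-\mathbb P(\mathcal E)=O(n^{-c'd}).$$
So $f_A$ is irreducible with probability $1-O(n^{-c'd})$. When it is irreducible, its $n-1$ roots are distinct and different from $d$, and $\mathcal O_4\ge1$.

The same argument, using (8) with $k=4$, now shows that $\mathcal O_4=1$ with probability $1-O(n^{-c'd})$. In that case $\Gamma$ is $4$-transitive on $n-1$ points. By (III), it contains $\mathrm{Alt}(n-1)$.

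Finally, by (II), conditioning on the multigraph being simple multiplies the failure probability by at most $e^{d^2}$. For $d\le c\log n$ this factor is at most $n^{cd}$. Taking $c=c'/3$ completes the proof. ∎

*Proof of Corollary 2.* Suppose $f_A$ is irreducible. Then $f_A(0)\ne0$, so $A$ is nonsingular. Let $v$ be an eigenvector for a root $\alpha$ of $f_A$. Since $\alpha$ is simple, we may scale $v$ to have entries in $\mathbb Q(\alpha)$. Its Galois conjugates are eigenvectors for all $n-1$ nontrivial eigenvalues, so they span $\mathbf 1^\perp$. A rational vector orthogonal to $v$ is orthogonal to all these conjugates, and is therefore constant. ∎
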